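\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lk}{\mathcal{L}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The sharp density of independent sets found by local algorithms\\ over sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A local algorithm decides whether a node belongs to an independent set by inspecting a bounded neighborhood decorated with independent random labels. Gamarnik and Sudan proved that on random $d$-regular graphs of large degree such algorithms miss the optimum by a constant factor, and Rahman and Vir\'ag showed that this factor tends to $1/2$. We determine the best achievable density up to an additive error $o(1/d)$. It equals $(\log d+\log\log d+1+o(1))/d$.

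Both bounds come from studying an independent set that changes gradually. For the upper bound, we show that two nearby outputs of a nearly optimal algorithm differ by an essentially acyclic system of exchanges, and we count such systems. For the lower bound, we build a Markov field on the tree that records a long sequence of augmentations, prove that it is not reconstructible, and simulate it by a local algorithm.
\end{abstract}

\section{Introduction}

In a local algorithm every node of a graph receives an independent random label, and then makes a decision by applying a common rule to its labeled neighborhood of some fixed radius. Almost all such neighborhoods in a random $d$-regular graph are trees. The density of the output is therefore determined on the infinite $d$-regular tree, where the output is known as a factor of i.i.d. Let $\hat\alpha_d$ be the supremum of the densities of independent sets obtained in this way, and let $\alpha_d$ be the limiting density of a largest independent set. A conjecture of Hatami, Lov\'asz and Szegedy~\cite{HLS} would imply that $\hat\alpha_d=\alpha_d$.

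Gamarnik and Sudan~\cite{GS} disproved this by showing that $\hat\alpha_d/\alpha_d\le \frac12+\frac1{2\sqrt2}+o(1)$ as $d\to\infty$. They ran the algorithm twice on correlated labels and obtained two independent sets with an overlap that random graphs do not permit. Rahman and Vir\'ag~\cite{RV} used many runs and proved $\hat\alpha_d\le(1+o(1))\log d/d$, which lowers the ratio to $1/2$. This matches, to first order, the density $(\log d-o(1))/d$ of the greedy algorithm~\cite{LW}. Wein~\cite{Wein} extended the first-order bound to low-degree polynomials. In a different direction, Cs\'oka and Harangi~\cite{CH} recently proved that $\hat\alpha_d<\alpha_d$ for every $d\ge18$.

The optimum $\alpha_d$ has been known up to $o(1/d)$ since the work of Frieze and {\L}uczak~\cite{FL}. In this paper we compute $\hat\alpha_d$ to the same precision:
\[
\hat\alpha_d=\frac{\log d+\log\log d+1+o(1)}{d}.
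\]
This requires improving both the upper bound and the lower bound. The result is asymptotic in $d$, and we obtain no explicit bound on the radius of the algorithms that attain it.

The same density appears in the study of the hard-core model, that is, of uniformly random independent sets. Brightwell and Winkler~\cite{BW} showed that above this density the model on the tree is reconstructible, meaning that distant nodes carry information about the root. Bhatnagar, Sly and Tetali~\cite{BST} proved non-reconstruction up to a density that is smaller by $(\log\log\log d+O(1))/d$. An algorithm, however, need not produce a uniformly random solution. For a related constraint satisfaction problem, Budzynski and Semerjian~\cite{BuS} found by the cavity method that biasing the measure improves the constant term of the clustering threshold. Our upper bound must allow for every bias a local algorithm can introduce, and our lower bound uses a strongly biased measure.

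Here is an informal source of the constant $1$. Let $I$ be an independent set of density $M/d$. Choose $k$ of its nodes and a tree on them, and ask that every edge of this tree be realized by an outside node whose only neighbors in $I$ are the two ends of the edge. The $k$ nodes can then be traded for $k-1$ new ones. By Cayley's formula, the expected number of such structures grows with $k$ like $(eMde^{-M})^k$. The base exceeds one precisely when $M<\log d+\log M+1$.

For the upper bound we use the coupling of~\cite{GS}. We add the coupled sets one at a time, as in~\cite{Wein}, and arrange them in a branching pattern, in the spirit of Huang and Sellke~\cite{HS}. Two further steps are needed. First, a node may leave the set and return later, which creates choices at no probabilistic cost. We control this effect through an auxiliary extremal problem for pairs of independent sets. Second, we prove that the exchanges between two nearby outputs can be put in order, and we bound the probability that such an order exists. Near-optimality of the algorithm, and a related count of ordered exchanges within a single set, are also used in~\cite{CH}.

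For the lower bound we start from a smaller set and apply a long sequence of trades along trees as above, gaining a little each time. The whole history forms a Markov field on the $d$-regular tree. We prove that it is not reconstructible by shifting time by one unit, an idea taken from the proofs of threshold saturation for spatially coupled codes~\cite{KRU,YJNP}. We then show that non-reconstructible fields can be simulated locally, by inserting edges and resampling around them. Galanis and Zhang~\cite{GZ} use edge insertion, and Galanis, \v{S}tefankovi\v{c} and Zhang~\cite{GSZ} use annealing, to sample in polynomial time under non-reconstruction and further hypotheses. Their updates have radius growing with the graph, so we prove the bounded-radius statement that we need.

Section~\ref{sec:prelim} states the main theorem together with three secondary theorems, and Section~\ref{sec:main} derives the former from the latter. The upper bound occupies Sections~\ref{sec:chains} and~\ref{sec:order}. The simulation theorem is proved in Section~\ref{sec:sim}, and the Markov field is constructed and analyzed in Section~\ref{sec:field}. These three parts can be read independently.

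\section{Preliminaries and main result}\label{sec:prelim}

\paragraph{Random graph preliminaries}
We write $\T_d$ for the infinite $d$-regular tree with root $\circ$, $\G_d(n)$ for the uniformly random $d$-regular graph on $n$ nodes, and $\G(n,d/n)$ for the Erd\H{o}s--R\'enyi graph. We compute in the configuration model, where $dn$ half-edges are paired uniformly. Statements that hold there with high probability (w.h.p.) also hold for $\G_d(n)$. We always let $n\to\infty$ first, with $d$ fixed. Logarithms are natural, $H$ is entropy, $\KL$ is relative entropy, and
\[
\ell=\log d,\qquad \Lambda=\log\log d,\qquad N=n/d.
\]
The independence ratio of $\G_d(n)$ converges in probability to a constant $\alpha_d$~\cite{BGT}, and by~\cite{FL}
\begin{equation}\label{eq:FL}
\alpha_d=\frac2d\bigl(\ell-\Lambda+1-\log2+o(1)\bigr)\qquad(d\to\infty).
\end{equation}

\paragraph{Local graph terminology}
Give the nodes of $\T_d$ independent uniform labels in $[0,1]$. A \emph{local rule} computes a value at each node as a measurable function of its labeled neighborhood of some finite radius, and commutes with automorphisms. One label encodes countably many independent ones, so we may use extra labels on nodes and half-edges whenever we wish. A \emph{local set} is a set of nodes, or of edges, computed by a local rule. Let $\hat\alpha_d$ be the supremum of $\pr(\circ\in I)$ over local independent sets $I$. This is the quantity studied in~\cite{GS}: the rule gives an independent set in every graph once we reject nodes whose neighborhood is not a regular tree and nodes with a selected neighbor.

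It is convenient to measure densities in units of $1/d$. For local sets $X,Y$ of nodes, a local function $f$ and adjacent nodes $u,v$, put
\[
|X|=d\,\pr(\circ\in X),\qquad \av f=d\,\E f(\circ),\qquad e(X,Y)=d^2\,\pr(u\in X,\ v\in Y).
\]
We call $|X|$ the \emph{mass} of $X$, and use the same notation for other invariant random sets and functions. The mass of a set of edges is $d^2/2$ times the probability that it contains a given edge. We need two standard facts.

\begin{proposition}\label{prop:basic}
\begin{enumerate}
\item[(a)] When the rules are run on $\G_d(n)$, w.h.p.\ $X$ has $|X|N+o(n)$ elements, and there are $e(X,Y)N+o(n)$ adjacent pairs in $X\times Y$.
\item[(b)] If $Z$ is computed by a local rule with finitely many values and $u,v$ are adjacent, then $H(Z_u)\ge\frac d2\,I(Z_u;Z_v)$, where $I(\,\cdot\,;\,\cdot\,)$ is mutual information.
\end{enumerate}
\end{proposition}

Part (a) follows from Chebyshev's inequality, as in~\cite{GS}. Part (b) is the edge--vertex entropy inequality~\cite{Bowen,BS,Rahman}.

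\paragraph{Our result}

\begin{theorem}[Main]\label{thm:main}
As $d\to\infty$,
\[
\hat\alpha_d=\frac{\log d+\log\log d+1+o(1)}d,
\qquad\text{and hence}\qquad
\frac{\hat\alpha_d}{\alpha_d}=\frac12+\frac{\log\log d+\frac12\log2+o(1)}{\log d}.
\]
\end{theorem}

In particular, every $d$-regular graph whose girth is large enough in terms of $d$ has an independent set of density $(\log d+\log\log d+1-o(1))/d$. We prove the upper bound in the following form.

\begin{theorem}\label{thm:upper}
Let $M^*=d\hat\alpha_d$. For every $\epsilon>0$ and all large $d$ we have $M^*<\ell+\log M^*+1+\epsilon$.
\end{theorem}

\paragraph{Markov fields and reconstruction}
Let every half-edge $e$ of $\T_d$ carry a \emph{letter} $\sigma_e$ from a finite alphabet $\Sigma$. We write $\bar e$ for the other half of the same edge. The \emph{spin} $\sigma_v\in\Sigma^d$ of a node lists the letters on its half-edges. Let $\nu$ be a permutation-invariant law on $\Sigma^d$ with one-coordinate marginal $\pi>0$. Let $\psi$ be a symmetric nonnegative matrix with $\sum_j\psi(i,j)\pi_j=1$ for all $i$. The \emph{Markov field} $(\nu,\psi)$ is the process whose law on each finite subtree $S$ is
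\[
\mu(\sigma_S)=\prod_{v\in S}\nu(\sigma_v)\prod_{\{e,\bar e\}\subset S}\psi(\sigma_e,\sigma_{\bar e}).
\]
The two letters on an edge have law $\omega(i,j)=\pi_i\psi(i,j)\pi_j$. Cutting the edge $\{e,\bar e\}$ leaves two half-trees, and the one that contains $e$ is the \emph{side} of $e$. The field is \emph{non-reconstructible} if $\sigma_e$ is independent of the tail $\sigma$-field of the side of $e$.

\begin{theorem}\label{thm:sim}
Let $d\ge3$ and let $(\nu,\psi)$ be non-reconstructible. For every $\gamma>0$ some local rule assigns letters so that the law of a spin is within $\gamma$ of $\nu$, and the law of the letters on an edge is within $\gamma$ of $\omega$, in total variation.
\end{theorem}

\begin{theorem}\label{thm:field}
For every $\epsilon\in(0,1)$ and all large $d$ there are a non-reconstructible Markov field $(\nu,\psi)$ and a set $\Sigma_*\subset\Sigma$ such that $\psi$ vanishes on $\Sigma_*\times\Sigma_*$ and $\nu(\Sigma_*^d)\ge(\ell+\Lambda+1-\epsilon)/d$.
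\end{theorem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:basic}(a) and~\eqref{eq:FL}, $M^*\le2\ell$ for large $d$. Theorem~\ref{thm:upper} then gives $M^*\le\ell+O(\Lambda)$, so $\log M^*\le\Lambda+o(1)$. A second application gives $M^*\le\ell+\Lambda+1+o(1)$.

For the lower bound, fix $\epsilon$ and a large $d$, and apply Theorem~\ref{thm:sim} to the field of Theorem~\ref{thm:field}. Select the nodes with spin in $\Sigma_*^d$, and then reject those with a selected neighbor. Both ends of an edge are selected with probability at most $\gamma$. We obtain a local independent set of density at least $\nu(\Sigma_*^d)-(d+1)\gamma$, and we let $\gamma\to0$. The formula for the ratio follows from~\eqref{eq:FL}.
\end{proof}

\section{Theorem~\ref{thm:upper}: Counting chains of independent sets}\label{sec:chains}

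In this section and the next we fix $\epsilon\in(0,1)$, take $d$ large, and put $\lambda=\log M^*$. We assume, for a contradiction, that
\begin{equation}\label{eq:assume}
M^*\ge\ell+\lambda+1+\epsilon.
\end{equation}
Since $M^*\le2\ell$, we have $\lambda=\Lambda+O(1)$. The \emph{gap} of a local independent set $I$ is $M^*-|I|\ge0$.

\paragraph{Coupled copies}
Suppose that a local set, or a tuple of local sets, is computed from labels $X_v$. Give every node a further uniform variable $\theta_v$. For $s\in[0,1]$, an \emph{$s$-copy} is the output of the same rule on labels that equal $X_v$ where $\theta_v\le s$ and are fresh elsewhere. All copies use the same $\theta$, and each uses its own fresh labels. Let $\F_s$ be generated by $\theta$ and the $X_v$ with $\theta_v\le s$. Given $\F_s$, a new $s$-copy is independent of everything constructed before it. A $1$-copy is the original, and a $0$-copy is independent of everything before it. Only finitely many labels affect the root, so masses vary continuously with $s$ when the fresh labels are held fixed.

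For a single set $I$ put $p_s(v)=\pr(v\in I\mid\F_s)$ and $\tau(s)=\av{p_s(1-p_s)}$. The symmetric difference of $I$ and an $s$-copy has mass $2\tau(s)$, as does that of two $s$-copies. Since $p_s$ is a martingale, $\tau$ is nonincreasing.

\paragraph{Chains}
A \emph{chain} is a sequence $I_0,\dots,I_K$ of local independent sets. At step $k\ge1$ we write
\[
U=\bigcup_{j<k}I_j,\qquad C=\bigcap_{j<k}I_j,\qquad A=C\setminus I_k,\qquad B=I_k\setminus U.
\]
Thus $A$ leaves for the first time and $B$ enters for the first time. No edge joins $C$ to $U$. Let $a=|A|$, $b=|B|$, and let $g$ be the gap of $I_k$. Let $y$ be the least mass of $(I_k\sd S)\cap(U\setminus C)$, where $S$ is the majority of three earlier sets, not necessarily distinct. The chain has \emph{width} $L$ if $|U\setminus C|\le e^L$ at every step.

We say that step $k$ \emph{saves} $\rho\ge0$ if the following holds w.h.p.\ on $\G_d(n)$. For every $B'\subset B$ that omits at most $2N/\lambda$ nodes, the bipartite graph between $B'$ and $U\setminus I_k$ belongs to a family that is determined by the node sets $I_0,\dots,I_k,B'$ and has probability at most $e^{-\rho N+o(n)}$ in $\G(n,d/n)$. Every step saves $0$. With $\phi(x)=x\log(e/x)\le1$, the \emph{exponent} of the step is
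\begin{equation}\label{eq:E}
E_k=\lambda(a-b)+\phi(a)+\phi(b)+\frac{b^2}2-(1+\epsilon-g)b+Ly+1-\rho.
\end{equation}

\begin{lemma}\label{lem:long}
A chain of width $L$ whose union has mass at most $\ell^4$ satisfies $\sum_kE_k\ge-3\ell^2$.
\end{lemma}

\begin{proof}
We first compare the two graph models. By a union bound, w.h.p.\ every set of $u\le\ell^5N$ nodes spans at most $\sqrt d\,N$ edges. Fix such a set and a graph on it with $m\le\sqrt d\,N$ edges. In the configuration model, pair the half-edges of these $m$ edges first, and then send the other $du-2m$ half-edges outside one at a time. The probability that the set induces the given graph is at most
\[
\Bigl(\frac{d^2}{dn-2m}\Bigr)^m\exp\Bigl(-\frac1{dn}\binom{du-2m}2\Bigr)\le\Bigl(\frac dn\Bigr)^m\exp\Bigl(-\frac{du^2}{2n}+\frac N2\Bigr).
\]
This is at most $e^N$ times the probability in $\G(n,d/n)$. We may therefore compute in that model.

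We count the tuples of node sets with the statistics of the chain, measuring logarithms in units of $N$ and ignoring $o(n)$ terms. Choosing a subset of mass $x'$ in a set of mass $x$ contributes at most $x'\log(ex/x')$. So $I_0$ contributes at most $2\ell^2+1$. At step $k$, the set $A$ contributes at most $\lambda a+\phi(a)$, the set $B$ at most $\ell b+\phi(b)$, and $I_k\cap(U\setminus C)$ at most $Ly+1$. The pairs inside $I_k$ that meet $B$ must be non-edges, which contributes $-b(|I_k|-b/2)$. The saving contributes $-\rho$. By~\eqref{eq:assume} these terms add up to at most $E_k$.

Each pair is used at most once, at the step where its later end first appears, so the events are independent. The expected number of tuples has exponent at most $2\ell^2+2+\sum_kE_k$. Such a tuple exists w.h.p.\ by Proposition~\ref{prop:basic}(a), so this exponent is nonnegative.
\end{proof}

\paragraph{Nodes that return}
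The term $Ly$ accounts for nodes that have already changed their state. We will show that if there are many of them, then there are two large independent sets that are far apart but have few edges between them. Call a pair $(I,I')$ of local independent sets \emph{$L$-sparse} if $|I|=|I'|$ and $e(I,I')\le2L|I\sd I'|+2$. We use two choices of parameters,
\[
(L_1,\beta_1)=\Bigl(4\lambda,\ \frac1{100}\Bigr),\qquad (L_2,\beta_2)=\Bigl(20\log\lambda,\ \frac{10L_2}\lambda\Bigr),
\]
and define
\[
\Phi_i=\sup\bigl\{|I|+\beta_i|I\sd I'|-M^*:\ (I,I')\text{ is $L_i$-sparse}\bigr\}.
\]
Taking $I'=I$ shows that $\Phi_i\ge0$. We drop the index $i$ in statements that hold for both choices.

\begin{lemma}\label{lem:trunc}
Suppose that $I_k$ is a new $s$-copy of a local independent set, and put $w=\av{\min(p_s,1-p_s)\mathbf 1_{U\setminus C}}$. Then $J=(I_k\cap U)\cup C$ is an independent set with gap $g+b-a\ge0$, and $\tau(s)\le w+a+b$. If $|U\setminus C|\le e^L$, then
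\begin{equation}\label{eq:trunc}
a-b+\beta w\le g+\Phi.
\end{equation}
\end{lemma}

\begin{proof}
The set $J$ is independent because no edge joins $C$ to $U$, and its mass is $|I_k|+a-b$. The bound on $\tau$ holds because $a=\av{(1-p_s)\mathbf 1_C}$ and $b=\av{p_s\mathbf 1_{U^c}}$.

Keep $U$ and $C$ fixed, and form $J^1,\dots,J^m$ in the same way from $m$ new $s$-copies. They are i.i.d.\ given $(\F_s,U,C)$. Let $q(v)$ be the conditional probability that $v\in J^1$. Apply Proposition~\ref{prop:basic}(b) to the tuple, divide by $m$, and let $m\to\infty$. The entropies converge to the conditional entropies of one copy, because the empirical counts are a sufficient statistic with entropy $O(\log m)$. Two indicators that are never both $1$ have mutual information at least $-\log(1-q(u)q(v))\ge q(u)q(v)$. Writing $H_2$ for binary entropy, we get
\[
e(J^1,J^2)=d^2\,\E[q(u)q(v)]\le2\av{H_2(q)}\le2w\log\frac{e|U\setminus C|}w\le2Lw+2.
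\]
The second inequality uses $H_2(x)\le\phi(\min(x,1-x))$ and concavity. Also $|J^1\sd J^2|=2\av{q(1-q)}\ge w$. So $(J^1,J^2)$ is $L$-sparse, and~\eqref{eq:trunc} follows from the definition of $\Phi$.
\end{proof}

Call an $L$-sparse pair with gap $g$ and $z=|I\sd I'|$ \emph{extremal} if it attains the supremum in $\Phi$ to within $\beta$, that is, if $g+\Phi\le\beta(z+1)$.

\begin{lemma}\label{lem:extend}
Let $(I,I')$ be extremal with $z\ge10^5L$, and put $x=10^3L$. As long as $|U\setminus C|\le e^L$, the chain $I_0=I$, $I_1=I'$ can be extended by a new $s$-copy of $I$ or of $I'$, for some $s$, so that the new step has $b=x$, saves $xz/20$, and has $E_k\le-1$.
\end{lemma}

\begin{proof}
Take a new $s$-copy $(\tilde I,\tilde I')$ of the pair. The larger of $|\tilde I\setminus U|$ and $|\tilde I'\setminus U|$ is $0$ at $s=1$ and exceeds $\ell/2$ at $s=0$. Choose $s$ so that it equals $x$, say for $\tilde I$, and put $I_k=\tilde I$.

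The set $P=(\tilde I'\setminus\tilde I)\cap U$ has mass between $z/2-x$ and $z/2$. It lies in $U\setminus I_k$, whose mass is at most $e^L+a$, and $a\le x+g\le z/40$. On $\G_d(n)$ there are thus at most $e^{2LzN}$ choices for $P$. By sparsity, at most $3LzN$ edges join $P$ to $B'$, while in $\G(n,d/n)$ the expected number is at least $xzN/5$. By Chernoff's bound the step saves $xz/12-2Lz\ge xz/20$.

By~\eqref{eq:trunc} and extremality, $a-x+\beta w\le\beta(z+1)$. Both choices of parameters satisfy $\lambda\beta\le10L$ and $2L/\beta-\lambda\le200L$. Hence $\lambda(a-x)+2Lw$ is at most $10L(z+1)$ if $a\ge x$, and at most $2L(z+1)+200Lx$ if $a<x$. Taking $S$ to be the original of $I_k$ gives $y\le2\tau(s)\le2(w+a+x)$. Substituting in~\eqref{eq:E},
\[
E_k\le12Lz+\frac{x^2}2+\frac{x(z+1)}{100}-\frac{xz}{20}\le-1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:phi1}
$\Phi_1=O(\lambda)$.
\end{lemma}

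\begin{proof}
Suppose that an extremal pair has $z\ge10^5L_1$. Apply Lemma~\ref{lem:extend} a total of $\lceil\ell^3\rceil$ times. The union stays below mass $\ell^4\le e^{L_1}$, and $E_1=O(\ell^2)$. This contradicts Lemma~\ref{lem:long}. So $z=O(\lambda)$, and $\Phi_1\le\beta_1(z+1)$.
\end{proof}

To use Lemma~\ref{lem:long} we need about $\ell^2$ steps, which forces a width of order $\lambda$. That is too crude for our purpose. The next lemma replaces $\ell^2$ by a power of $\lambda$. Call a chain \emph{short} if $K\le\lambda^{15}$, all gaps and all masses $|I_k\sd I_0|$ are at most $\lambda^2$, and all the savings used are at most $\lambda^4$. A short chain has width $L_2$.

\begin{lemma}\label{lem:short}
A short chain satisfies $\sum_kE_k\ge-\lambda^{13}$, where $L=L_2$ in~\eqref{eq:E}.
\end{lemma}

\begin{proof}
Start from $I_0$ and append $\lceil\ell^3\rceil$ copies of the whole chain, one after another. Let $W$ be the union of all sets that precede the current copy $\tilde I_0,\dots,\tilde I_K$. Choose the parameter $s$ of this copy so that $R=\tilde I_0\setminus W$ has mass $x=\lambda^6$. The total union has mass at most $\ell^4$. We repeat the count in Lemma~\ref{lem:long}.

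Apply Lemma~\ref{lem:trunc}, with index $1$, to $\tilde I_0$ and all the sets that precede it. With Lemma~\ref{lem:phi1} it gives $|\tilde I_0\sd I_0|=O(x)$. So the choice of $\tilde I_0\cap W$ contributes $O(\lambda x)$. The choice of $R$ and the non-edges of $\tilde I_0$ that meet $R$ contribute at most $x\ell+1-x(|I_0|-x/2)$. The sum is at most $x^2$.

Now consider step $k$ inside the copy, with $U,C,A,B$ defined relative to this copy alone. Split $B$ into $P_k=B\cap W$, of mass $r$, and $B'=B\setminus W$. We count as before with $B'$ in place of $B$, with the following changes.
\begin{itemize}
\item Replacing $b$ by $b-r$ in~\eqref{eq:E} adds at most $O(\lambda r)$, since $b\le\lambda^2$.
\item The choice of $P_k$ adds $r\log(e|W|/r)\le O(\lambda r)+1/K$.
\item If $r>1/\lambda$ we give up the saving, which adds at most $\lambda^5r$.
\item The pairs between $P_k$ and $R\cap\tilde I_k$ are non-edges, which subtracts at least $(x-\lambda^2)r$.
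\end{itemize}
The last pairs have not been used elsewhere. Their later end is in $R$, their other end is outside $\tilde I_0$, and the sets $P_k$ are disjoint. The step therefore contributes at most $E_k+1/K$. We conclude that $0\le3\ell^2+\lceil\ell^3\rceil\bigl(x^2+1+\sum_kE_k\bigr)$.
\end{proof}

\begin{lemma}\label{lem:phi2}
$\Phi_2=O(L_2^2/\lambda)$.
\end{lemma}

\begin{proof}
An extremal pair for index $2$ is also $L_1$-sparse. Hence $z/100\le g+\Phi_1\le\beta_2(z+1)+O(\lambda)$, and $z=O(\lambda)$. Suppose that $z\ge10^5L_2$, and use Lemma~\ref{lem:extend} to build a chain with $K=\lfloor\lambda^{15}\rfloor$. At each step, Lemma~\ref{lem:trunc} with index $1$ gives $\tau(s)=O(\lambda)$, so $|I_k\sd I_0|=O(\lambda)$. The construction can therefore continue, and the chain is short. Since $E_1=O(\lambda^2)$, this contradicts Lemma~\ref{lem:short}. So $z=O(L_2)$, and $\Phi_2\le\beta_2(z+1)$.
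\end{proof}

\section{Theorem~\ref{thm:upper}: Ordering the exchanges}\label{sec:order}

From now on $L=L_2$ and $K=\lfloor\lambda^{15}\rfloor$. We begin with two auxiliary lemmas. The first is a local form of K\H{o}nig's theorem, proved with short augmenting paths as in~\cite{EL}.

\begin{lemma}\label{lem:konig}
For local independent sets $I,I'$ and $\gamma>0$ there is a local matching $\M$ between $I\setminus I'$ and $I'\setminus I$ with $|\M|\ge|I\cup I'|-M^*-\gamma$.
\end{lemma}

\begin{proof}
Fix an integer $j>2M^*/\gamma$. Among the augmenting paths of length at most $2j+1$, random priorities select a disjoint family that contains a fraction of them bounded below in terms of $d$ and $j$. So if $|\M|$ is close enough to its supremum, the ends of such paths have mass less than $\gamma/2$. Let $Z_0$ consist of the other unmatched nodes of $I\setminus I'$. Let $Z_{i+1}$ consist of $Z_0$ and the partners of the neighbors of $Z_i$ in $I'$. For $i\le j$ all these neighbors are matched. Some $i<j$ has $|Z_{i+1}|-|Z_i|\le M^*/j$. Add $Z_i$ to $I'$ and remove its neighbors. The result is a local independent set, so
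\[
M^*\ge|I'|+|Z_i|-(|Z_{i+1}|-|Z_0|)\ge|I\cup I'|-|\M|-\gamma.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:digraph}
Let $1\le m\le L^3$ and $\zeta=2\lambda^{-1/10}$. In a random digraph on $q=mN$ vertices with arc probability $1/N$, the probability that every strongly connected component has at most $\zeta N$ vertices is at most
\[
\exp\Bigl(N\Bigl(-\frac{m^2}2+m\log m+1+\frac{\epsilon m}4\Bigr)+o(n)\Bigr).
\]
\end{lemma}

\begin{proof}
Consider first an acyclic digraph. List its sinks. Then, for $j=1,2,\dots$, append the vertices whose out-neighbors are all among the first $j$ listed and include the $j$-th, breaking ties by a fixed order. Record for each vertex the value of $j$ at which it was appended, or $0$ for a sink. This record determines the list. It prescribes one arc for each nonzero entry, and it forbids all $\binom q2$ forward arcs. Summing over records,
\begin{equation}\label{eq:acyclic}
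\pr(\text{acyclic})\le(1+q/N)^q(1-1/N)^{\binom q2}=(1+m)^q\,e^{-Nm^2/2+o(n)}.
\end{equation}

Put $\gamma=L^{-1/2}$. The probability that the digraph can be made acyclic by deleting at most $\gamma q$ arcs exceeds~\eqref{eq:acyclic} by a factor of at most
\[
\sum_{j\le\gamma q}\binom{q^2}j(N-1)^{-j}\le(em/\gamma)^{\gamma q+o(n)}\le e^{\epsilon q/4+o(n)}.
\]

Suppose that this is not possible, and that all components are small. Order the components topologically and group them into at most $m+1$ consecutive layers of at most $2N$ vertices. There are at most $(m+1)^q$ layerings, and the arcs that a layering forbids are absent with probability at most $e^{-Nm^2/2+q}$. Choose in each component a spanning tree directed toward a root. Each vertex has at most one out-neighbor in this forest, in its own layer, so the expected number of such forests is at most $3^q$. More than $\gamma q$ other arcs lie inside the components, since deleting them leaves an acyclic digraph. Given the forest there are at most $\zeta Nq$ places for these arcs, so this has probability at most $(e\zeta/\gamma)^{\gamma q}$. As $\gamma\log(\gamma/\zeta)\to\infty$, the product of the four factors is below the bound in~\eqref{eq:acyclic}. Finally, $m\log(1+m)\le m\log m+1$.
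\end{proof}

Fix a local independent set $I$ with gap $g\le1/\lambda$, and choose $s_0$ with $\tau(s_0)=L^3$. For $s\ge s_0$, consider the chain formed by $K+1$ new $s$-copies of $I$. It is short, and at step $k$
\[
a_k=\av{p_s^k(1-p_s)}\le L^3,\qquad b_k=\av{p_s(1-p_s)^k}\le L^3,\qquad y\le2L^3.
\]
Let $\Delta_k(s)=g+b_k-a_k\ge0$ be the gap of the set $J$ of Lemma~\ref{lem:trunc}. We show that $J$ is always nearly optimal. Call a step \emph{late} if $K/\sqrt\lambda\le k\le K$.

\begin{lemma}\label{lem:nodip}
For every late $k$ and every $s\ge s_0$ we have $\Delta_k(s)\le\lambda^{-1/5}$.
\end{lemma}

\begin{proof}
With no savings, $E_j\le-\lambda\Delta_j+O(L^6)$. Lemma~\ref{lem:short} gives $\sum_j\Delta_j=O(KL^6/\lambda)$. Since $x(1-x)^{j-1}\le1/j$, both $a_j-a_{j+1}$ and $b_j-b_{j+1}$ lie in $[0,L^3/j]$. So $|\Delta_{j+1}-\Delta_j|\le L^3/j$. If $\Delta_k>\lambda^{-1/5}$, then $\Delta_j>\lambda^{-1/5}/2$ whenever $0\le k-j\le k\lambda^{-1/5}/(4L^3)$. This gives $\sum_j\Delta_j\ge K\lambda^{-9/10}/(8L^3)$, a contradiction.
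\end{proof}

\begin{lemma}\label{lem:saving}
At $s=s_0$, every late step saves some $\rho\le L^6$ with
\[
\rho\ge\frac{b^2}2-2b\log b+b-\frac{\epsilon b}4-O(1).
\]
\end{lemma}

\begin{proof}
We may assume $b\ge2$. By symmetry we may take the current set to be $I$ itself, and the earlier sets to be $k$ of its $s_0$-copies. Now vary the parameter $s\in[s_0,1]$ of these $k$ copies, holding their fresh labels fixed, and let $J(s)=(I\cap U(s))\cup C(s)$. The sets $A$ and $B$ will always refer to $s_0$. We have $J(1)=I$ and $J(s_0)=(I\setminus B)\cup A$, and each $J(s)$ is independent with gap at most $\lambda^{-1/5}$. Let $I'$ be one more $s_0$-copy. Then
\begin{equation}\label{eq:inside}
|J(s)\setminus(I\cup I')|=\av{p_s^k(1-p_s)(1-p_{s_0})}\le\frac1k\av{p_s(1-p_{s_0})}=\frac{L^3}k\le\frac1\lambda.
\end{equation}

Take the matching $\M$ of Lemma~\ref{lem:konig} with $\gamma=1/\lambda$. The set $J(s)$ contains at most one end of each of its edges. By~\eqref{eq:inside}, the edges with no end in $J(s)$ have mass at most
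\[
|I\cup I'|-|\M|-|J(s)\cap(I\cup I')|\le2\lambda^{-1/5}.
\]
The unmatched part of $I'\setminus I$ has mass at most $g+1/\lambda$. So, by~\eqref{eq:inside} at $s_0$, the edges of $\M$ with an end in $A$ form a set $\M_0$ of mass at least $a-3/\lambda$. Their other ends lie in $B$, because no edge joins $C$ to $U$.

Any local subset of $\M_0$ can be split as follows. The fraction of its edges whose $B$-end lies in $J(s)$ moves continuously from $0$ to $1$. Choose $s$ so that it is $1/2$, and let these edges be the first part. Let the second part consist of the edges whose $A$-end lies in $J(s)$, and discard the rest. Since $J(s)$ is independent, no $B$-end of the first part is adjacent to an $A$-end of the second. Start from $\M_0$ and split repeatedly until all parts have mass at most $\lambda^{-1/10}$. This takes at most $2L^3\lambda^{1/10}$ splits, and discards mass at most $4L^3\lambda^{-1/10}$.

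To a matching between $A$ and $B$ associate a digraph on its edges, with an arc from $e$ to $f\ne e$ when the $B$-end of $e$ is adjacent to the $A$-end of $f$. For the matching just constructed, every strongly connected component lies in one part. Recall that $|a-b|\le\lambda^{-1/5}$, and put $m=b-L^{-3}$. Then w.h.p., for every admissible $B'$, there is a matching of $mN$ edges between $A$ and $B'$ whose digraph has no component larger than $\zeta N$.

We bound the probability of this event in $\G(n,d/n)$. The matching omits at most $2L^{-3}N$ nodes on each side, and these can be chosen in $e^{O(N)}$ ways. The expected number of perfect matchings between the remaining nodes is $(mN)!\,N^{-mN}=e^{N(m\log m-m)+o(n)}$. Given the matching, its digraph is distributed as in Lemma~\ref{lem:digraph}. The total exponent is at most $-m^2/2+2m\log m-m+\epsilon m/4+O(1)$, and replacing $m$ by $b$ changes it by $O(1)$.
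\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Consider a late step at $s=s_0$. Put $q=\min(p_s,1-p_s)$. Given $\F_s$, a node lies in $U\setminus C$ with probability at least $2q(1-q)\ge q$, so $\av{q^2}\le w$. The majority of $I_0,I_1,I_2$ differs from $\{p_s>1/2\}$ in mass at most $3\av{q^2}$. Inside $U\setminus C$, the set $I_k$ differs from $\{p_s>1/2\}$ in mass $w$. Hence $y\le4w$.

Insert this and Lemma~\ref{lem:saving} in~\eqref{eq:E}, using $\phi(a)=\phi(b)+o(1)$. The terms $b^2/2$ and $2b\log b$ cancel, and we obtain
\[
E_k\le\lambda(a-b)+4Lw-\frac{\epsilon b}2+O(1).
\]
By~\eqref{eq:trunc} with index $2$ and Lemma~\ref{lem:phi2}, $\lambda(a-b)+10Lw\le O(L^2)$. Also $L^3=\tau(s_0)\le w+2b+1$. Therefore
\[
E_k\le O(L^2)-6Lw-\frac{\epsilon b}2\le O(L^2)-\frac{\epsilon L^3}4\le-1.
\]
The at most $K/\sqrt\lambda$ other steps have $E_k\le O(L^6)$. Thus $\sum_kE_k\le-K/2$, which contradicts Lemma~\ref{lem:short}. So~\eqref{eq:assume} is false.
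\end{proof}

\section{Proof of Theorem~\ref{thm:sim}}\label{sec:sim}

In this section $d$ and the field are fixed, and implied constants may depend on them. We insert the edges gradually and follow a nonnegative quantity $D$ that measures how far the best local rule is from the field. We will show that $D$ grows at rate $O(D)$. Since it starts at zero, it stays there.

\paragraph{Reductions}
For a function $\xi$ on $\Sigma$ with $\sum_i\pi_i\xi(i)=0$, put $(\mathsf T\xi)(i)=\E[\xi(\sigma_{\bar f})\mid\sigma_e=i]$, where $f\ne e$ is another half-edge at the node of $e$. The spectral radius of $\mathsf T$ is at most $(d-1)^{-1/2}$. This is the Kesten--Stigum bound~\cite{KS}: for a larger eigenvalue, the normalized sums of an eigenvector over the generations form an $L^2$-bounded martingale, whose limit is tail measurable and correlated with $\sigma_e$.

Replace $\psi$ by $(1-\gamma')\psi+\gamma'$ for a small $\gamma'>0$. This amounts to cutting each edge with probability $\gamma'$ and sampling independently on the components. It preserves non-reconstruction, even if the cuts are revealed, and it multiplies $\mathsf T$ by $1-\gamma'$. We may thus assume that $\psi>0$ and that, for some Euclidean norm and some $\vartheta<1$,
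\begin{equation}\label{eq:KS}
(d-1)|\mathsf T\xi|^2\le\vartheta|\xi|^2.
\end{equation}

\paragraph{The deficit}
Let $G_p$ be obtained from the configuration model by keeping each edge with probability $p$. The remaining half-edges are \emph{closed}, and their pairing is forgotten. A \emph{$p$-rule} is a local rule that looks only along kept edges and gives each node a spin in the support of $\nu$. Nodes whose neighborhood is not a tree receive an arbitrary such spin. If the letters on a kept edge of the tree have law $\omega'$, the \emph{deficit} of the rule is
\begin{equation}\label{eq:deficit}
\limsup_{n\to\infty}\frac1n\Bigl(-H(\sigma\mid G_p)-\E\sum_v\log\nu(\sigma_v)-\E\!\!\sum_{\{e,\bar e\}\in G_p}\!\!\log\psi(\sigma_e,\sigma_{\bar e})\Bigr)+\frac{pd}2\KL(\omega'\|\omega).
\end{equation}
Let $D(p)$ be the infimum of the deficits of $p$-rules.

The \emph{extended spin} $\hat\sigma_v$ records $\sigma_v$, which half-edges at $v$ are closed, and the letters opposite the others. Its ideal law $\nu_p$ is obtained by sampling $\sigma_v$ from $\nu$, keeping each half-edge with probability $p$, and placing $j$ opposite a kept letter $i$ with probability $\psi(i,j)\pi_j$, all independently.

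For the analysis we \emph{pin} each node independently with probability $s$. Suppose that each kept half-edge carries a \emph{message} from a finite set. The message is a function of the graph, spins and pins within a bounded distance on its own side. Of a pinned node it sees only the letter facing it, and it sees nothing behind that node. Let $\mathsf r$ be the joint law, on the tree, of the extended spin and the incoming messages at a node conditioned to have no pinned neighbor. Let $\mathsf r^\otimes$ have the same law of the extended spin, but with the messages drawn independently, each from its $\mathsf r$-law given the two letters on its edge.

\begin{lemma}\label{lem:indep}
If a $p$-rule has deficit $D$, then the law of its extended spin has relative entropy at most $D$ with respect to $\nu_p$. In particular $D\ge0$. Moreover $\KL(\mathsf r\|\mathsf r^\otimes)\le D/(s(1-s)^d)$.
\end{lemma}

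The point is that the last bound does not depend on the radius of the rule or of the messages.

\begin{proof}
Let $m$ be the number of kept half-edges. By Stirling's formula, $H(G_p)=dnH_2(p)+\E[\frac m2\log\frac me]+o(n)$, where $H_2$ is binary entropy. The logarithm of the number of graphs compatible with $\hat\sigma$ has mean $\E[\frac m2\log\frac me]-\frac{pdn}2H(\omega')+o(n)$, since the empirical edge law concentrates. Substitute these in $H(\sigma\mid G_p)=H(\hat\sigma)+H(G_p\mid\hat\sigma)-H(G_p)$. We find that
\[
D=\limsup_n\,(R_1+R_2)/n.
\]
Here $R_1$ is the relative entropy of $\hat\sigma$ with respect to $\nu_p^{\otimes n}$, and $R_2$ is the mean relative entropy of $G_p$, given $\hat\sigma$, with respect to the uniform compatible graph. Superadditivity of $R_1$ proves the first claim.

Let $\Pi$ be the set of pinned nodes with no pinned neighbor. Reveal $\hat\sigma$, the pins, $\Pi$, and all edges that do not meet $\Pi$. This determines the message on every half-edge that still awaits a partner in $\Pi$. In the uniform compatible graph, these half-edges are attached to $\Pi$ by independent uniform bijections, one for each ordered pair of letters. A uniform arrangement of the messages is an independent sample conditioned on an event of probability $n^{-O(1)}$. Let $\mathsf r_n$ be the empirical law of the extended spins and incoming messages over $\Pi$. By the method of types, the event $\#\Pi\cdot\KL(\mathsf r_n\|\mathsf r_n^\otimes)\ge cn$ has probability at most $n^{O(1)}e^{-cn}$ for the uniform compatible graph. For the true graph, $\mathsf r_n\to\mathsf r$, so the event holds w.h.p.\ for each $c<s(1-s)^d\KL(\mathsf r\|\mathsf r^\otimes)$. By data processing, $R_2\ge cn-o(n)$.
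\end{proof}

Fix $p_1<1$, put $p_0=1/(2d)$, and let $p\in[p_0,p_1]$. Suppose that $D(p)<s^2$ for a sufficiently small $s$. The constants below, and the required smallness of $s$, are uniform in $p$. Take $p$-rules whose deficits tend to $D(p)$ and whose laws on the percolated tree converge weakly to a law $\mathsf m$. Lemma~\ref{lem:indep} passes to this limit. Under $\mathsf m$ the extended spin has law $\nu_p+O(s)$, and the letters on a kept edge have law $\hat\omega=\omega+O(s)$. Define
\[
\hat\psi(i,j)=\psi(i,j)\,\omega(i,j)/\hat\omega(i,j)=\psi(i,j)+O(s).
\]
For any rule,~\eqref{eq:deficit} is unchanged when $(\psi,\omega)$ is replaced by $(\hat\psi,\hat\omega)$. We use it in this form, and call its first term the \emph{free energy}. The \emph{Gibbs law} of a finite region, given the letters facing it, has weights $\prod\nu\prod\hat\psi$.

\begin{lemma}\label{lem:gibbs}
Under $\mathsf m$, the spins in a finite region have the Gibbs law given the graph and the spins outside.
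\end{lemma}

\begin{proof}
This is the usual variational argument; compare~\cite{Shriver}. Fix $r$. Run a rule, select centers independently with probability $\delta$, and retain those with no other center within distance $2r+2$. Resample the radius-$r$ ball around each retained center from its Gibbs law.

Conditioning on the centers can only lower the entropy of the output. Before the resampling, the joint entropy of the balls given the outside is at most the sum of their entropies given their shapes and the letters facing them. The free energy therefore drops by at least $(\delta-O_r(\delta^2))\kappa$, where $\kappa$ is the mean relative entropy of this conditional law of a ball with respect to the Gibbs law. The edge law moves by $O_r(\delta)$, so in the limit along our sequence the second term of the deficit is $O_r(\delta^2)$. Minimality forces $\kappa=0$ under $\mathsf m$. As $r$ is arbitrary, the lemma follows.
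\end{proof}

Define messages $\eta^r_e$, which are probability vectors on $\Sigma$, as follows. If $r=0$ or the node of $e$ is pinned, then $\eta_e^r$ is the point mass at $\sigma_e$. Otherwise
\[
\eta_e^{r}(i)\ \propto\sum_{\sigma':\,\sigma'_e=i}\nu(\sigma')\prod_{f\ne e\text{ kept}}\ \sum_j\hat\psi(\sigma'_f,j)\,\eta^{r-1}_{\bar f}(j),
\]
where $f$ ranges over the half-edges at that node. Write $\eta_e^r(i)=\pi_i(1+\xi_e^r(i))$.

\begin{lemma}\label{lem:small}
Under $\mathsf m$, for all large $r$, we have $\E|\xi_e^r|^2=O(s)$ both for kept and for closed $e$.
\end{lemma}

\begin{proof}
Let $q_r=\E|\xi_e^r|^2$ for kept $e$. By Lemma~\ref{lem:gibbs}, the law of the letters on a kept edge, given its two messages, is proportional to $\eta_e^r(i)\hat\psi(i,j)\eta_{\bar e}^r(j)$. It therefore equals
\[
\omega(i,j)\bigl(1+\xi_e^r(i)+\xi_{\bar e}^r(j)\bigr)+O\bigl(s+|\xi_e^r||\xi_{\bar e}^r|\bigr).
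\]
Its mean is $\hat\omega$, so taking $i=j$ gives $\E\xi_e^r=O(s+q_r)$. Multiplying by $\xi_e^r$ and averaging then gives
\begin{equation}\label{eq:means}
\E[\xi_e^r\mid\sigma_e,\sigma_{\bar e}]=O(s+q_r).
\end{equation}
At an unpinned node the recursion is a ratio of multilinear expressions whose denominator is bounded below. Hence
\[
\xi_e^{r+1}=\sum_{f\ne e\text{ kept}}\mathsf T\xi_{\bar f}^r+O\Bigl(s+\sum_{f\ne f'}|\xi_{\bar f}^r||\xi_{\bar f'}^r|\Bigr).
\]
Under $\mathsf r^\otimes$ the incoming messages are conditionally independent. By~\eqref{eq:KS} and~\eqref{eq:means}, the mean square of the right side is then at most $\vartheta q_r+O(s+q_r^{3/2})$, whether $e$ is kept or closed. For a bounded function $F\ge0$, the triangle inequality and the bound on Hellinger distance by relative entropy give
\[
(\E_{\mathsf r}F)^{1/2}\le(\E_{\mathsf r^\otimes}F)^{1/2}+O\bigl(\KL(\mathsf r\|\mathsf r^\otimes)^{1/2}\bigr).
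\]
By Lemma~\ref{lem:indep} the relative entropy is $O(s)$. A pin at the node or at a neighbor has probability $O(s)$. So, for a fixed $\vartheta'\in(\vartheta,1)$,
\begin{equation}\label{eq:contract}
q_{r+1}\le\vartheta'q_r+O(s+q_r^{3/2}),
\end{equation}
and the same bound holds for $\E|\xi_e^{r+1}|^2$ with $e$ closed.

It remains to start the recursion. Fix $r_0$ and let $s\to0$. By Lemma~\ref{lem:indep} and induction on $r\le r_0$, the joint law of a message and the letters on its edge approaches the corresponding law for the percolated field without pins. By non-reconstruction, the value of $q_{r_0}$ for that field is as small as we wish when $r_0$ is large, uniformly in $p$. So for small $s$ the iteration~\eqref{eq:contract} contracts from $r_0$ on, and $\limsup_rq_r=O(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Fix $r$ as in Lemma~\ref{lem:small}. For a closed half-edge let $\eta=\pi(1+\xi)$ be the depth-$r$ message without pins. By Lemma~\ref{lem:gibbs} it is a conditional expectation of the message with pins, and its mean is the law of the letter. So $\E|\xi|^2=O(s)$ and $\E\xi=O(s)$.

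We build a $(p+\delta)$-rule. Declare each kept edge new with probability $\delta/(p+\delta)$, and run a rule from our sequence on the other edges. Its output does not depend on the new edges. For each new edge with no other new edge within distance $2r+2$, resample the nodes at distance less than $r$ from its ends, using the Gibbs law with this edge present. Adding the edge multiplies the partition function of that region by
\[
Z=\sum_{i,j}\eta(i)\hat\psi(i,j)\eta'(j),
\]
where $\eta$ and $\eta'$ come from the two sides and are independent. As in Lemma~\ref{lem:gibbs}, the free energy increases by at most $-\frac{d\delta}2\E\log Z+O_r(\delta^2)$, and the second term of the deficit is $O_r(\delta^2)$ in the limit.

Write $\pi_i\hat\psi(i,j)\pi_j=\omega(i,j)^2/\hat\omega(i,j)=\omega(i,j)+\Delta(i,j)$. Then $\Delta=O(s)$ and $\sum\Delta=O(s^2)$, and
\[
Z-1=\sum_{i,j}\omega(i,j)\xi(i)\xi'(j)+\sum_{i,j}\Delta(i,j)\bigl(\xi(i)+\xi'(j)+\xi(i)\xi'(j)\bigr)+O(s^2).
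\]
By independence, both $\E(Z-1)$ and $\E(Z-1)^2$ are $O(s^2)$. Since $Z$ is bounded below, $-\E\log Z\le O(s^2)$. Therefore
\[
D(p+\delta)\le D(p)+O(s^2)\,\delta+O_r(\delta^2).
\]
Let $\delta\to0$ and then $s^2\downarrow D(p)$. The upper right derivative of $D$ is at most $cD(p)$, for a constant $c$, wherever $D(p)$ is small.

Adding edges without resampling shows that $D(p+\delta)\le D(p)+o(1)$ as $\delta\to0$, uniformly in $p$. So $D$ has no upward jumps. Also $D(p_0)=0$, because at $p_0$ all components are finite, and we can sample exactly on those below any given size. For each small $\gamma''>0$, the function $D$ therefore never crosses $\gamma''e^{2cp}$ on $[p_0,p_1]$. Hence $D(p_1)=0$. Choose $p_1$ close to $1$, generate the percolation from the labels, and apply the first claim of Lemma~\ref{lem:indep}.
\end{proof}

\section{Proof of Theorem~\ref{thm:field}}\label{sec:field}

Fix an integer $k_0\ge4/\epsilon$ and put $c_0=3k_0+10$. Implied constants may depend on $k_0$. Let
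\[
\delta=\Lambda^{-2},\qquad h=\ell^{-2},\qquad M_0=\ell-c_0\Lambda,\qquad T=\Bigl\lceil\frac{(c_0+1)\Lambda+1-\epsilon}{\delta h}\Bigr\rceil,
\]
so that $hT=O(\Lambda^3)$.

\paragraph{The field}
Each node has a \emph{type}. For each \emph{time} $t\in\{1,\dots,T\}$ there is a type $B_t$ (\emph{births}) of mass $h$ and a type $A_t$ (\emph{deaths}) of mass $(1-\delta)h$. A further type $A_\infty$ has mass $M_0-(1-\delta)hT$. All other nodes have type $0$. We write $B$ for the union of all $B_t$, and $A_{\ge t}$ includes $A_\infty$. The independent set just before time $t$ will be
\[
I_t=A_{\ge t}\cup B_{<t},\qquad |I_t|=M_0+\delta h(t-1).
\]
In particular $0\le|I_{T+1}|-(\ell+\Lambda+1-\epsilon)=o(1)$.

Some half-edges of births and deaths are \emph{ports}. Each birth and each death has an \emph{up} port with probability $1-\delta$. Independently, a birth has a \emph{down} port with probability $(1-\delta)^2$, and a death has a $\mathrm{Binomial}(k_0,1/k_0)$ number of down ports. Ports occupy uniformly random distinct positions, and the other half-edges are \emph{plain}. The letter of a half-edge records the type of its node and whether it is plain, up or down. This defines $\nu$. We identify a plain letter with its type.

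The \emph{mate} $\bar i$ of a port letter $i$ has the same time, the opposite direction, and $A$ and $B$ interchanged. Our choices give $\pi_{\bar i}=\pi_i=(1+O(\delta))h/d^2$. On nonzero letters put
\[
\psi(i,\bar i)=1/\pi_i\ \text{ for ports},\qquad \psi(A_u,B_t)=\psi(B_t,A_u)=1\ \text{ for plain letters with }u<t,
\]
and $\psi=0$ otherwise. For a plain letter $i\ne0$, let $F_i$ be the set of nonzero letters $j$ with $\psi(i,j)=0$. The conditions $\sum_j\psi(i,j)\pi_j=1$ determine the remaining entries. They give $\psi(i,0)=0$ for ports, and
\[
\psi(i,0)=1+\pi(F_i)/\pi_0=1+O(\ell/d)\ \text{ for plain }i\ne0,\qquad\psi(0,0)=1+O(\ell^2/d^2).
\]
Let $\Sigma_*$ consist of all letters of the types in $I_{T+1}$. Then $\psi$ vanishes on $\Sigma_*\times\Sigma_*$, and it remains to prove non-reconstruction.

The edges between ports join births and deaths into \emph{clusters}. A cluster has a single time. It is a finite tree, generated by a subcritical branching process from its \emph{top}, the unique node without an up port. For a function $f$ of clusters put
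\[
[f]_t=d\,\E\bigl[f(S);\ \circ\text{ is the top of a cluster }S\text{ of time }t\bigr].
\]
If $f(S)=\sum_{v\in S}f_0(v)$, then $[f]_t=\av{f_0\mathbf 1_{A_t\cup B_t}}$ by the mass transport principle.

\paragraph{Messages}
We consider several observers. The observer at \emph{level} $a\in\{1,\dots,T\}$ knows the \emph{class} of every node, namely which of
\[
A_{<a},\qquad A_{\ge a},\qquad B_{<a},\qquad\{0\}\cup B_{\ge a}
\]
contains its type. Nodes of the last class are \emph{free}. At level $0$ there is only one class. Fix a level. Let $\eta_e$ be the limit, as $r\to\infty$, of the law of $\sigma_e$ given the classes on the side of $e$ and the spins at depth at least $r$ on that side. The limit exists by backward martingale convergence. Put $\Lk_e(i)=\sum_j\psi(i,j)\eta_{\bar e}(j)$.

Let $Q$ be the law of a message, and let $P_i$ and $R_i$ be the laws of $\eta_e$ and $\eta_{\bar e}$ given $\sigma_e=i$. Then
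\[
dP_i=\frac{\eta(i)}{\pi_i}\,dQ,\qquad R_i=\sum_j\psi(i,j)\pi_jP_j,\qquad dR_i=\Lk(i)\,dQ.
\]
Let $S$ be a finite subtree, and let $\partial S$ be the set of its half-edges that lead outside. Given the spins in $S$, the incoming messages are independent with laws $R_{\sigma_e}$. The limiting posterior on $S$, given all classes and all distant spins, is
\begin{equation}\label{eq:posterior}
\mathsf P(\sigma'_S)=\frac1{Z_S}\,\mu(\sigma'_S)\prod_{e\in\partial S}\Lk_e(\sigma'_e)
\end{equation}
for configurations with the observed classes, where $Z_S$ is the normalizing sum. The message $\eta_e$ is obtained from~\eqref{eq:posterior} for a single node $v$ by omitting the factor $\Lk_e$. Put $Z(\eta,\eta')=\sum_{i,j}\eta(i)\psi(i,j)\eta'(j)$. Then $Z_v$ is $Z(\eta_e,\eta_{\bar e})$ times a quantity that does not involve $\eta_{\bar e}$, and by induction
\begin{equation}\label{eq:bethe}
\log Z_S=\sum_{v\in S}\log Z_v-\sum_{\{e,\bar e\}\subset S}\log Z(\eta_e,\eta_{\bar e}).
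\end{equation}

Making one port plain multiplies the $\nu$-weight of a spin by $\Omega(\delta d)$. Hence every message gives the port letters total weight $O(1/(\delta d))$. It follows that
\begin{equation}\label{eq:pointwise}
\Lk(0)=1+O(\ell/d),\qquad
\Lk(i)=\begin{cases}1-\eta(F_i)+O(\ell/d)&i\ne0\text{ plain},\\ O(d/(\delta h))&i\text{ a port}.\end{cases}
\end{equation}
In particular, a message from a free node has $\eta(0)\ge e^{-O(\ell)}$. Thus
\begin{equation}\label{eq:logZ}
|\log Z(\eta,\eta')|=O(\ell)\quad\text{whenever one of the messages comes from a free node.}
\end{equation}
At level $a$ this covers every edge at a birth or death of time at least $a$.

\paragraph{A conserved quantity}
If a cluster is moved one step later, its births may have more neighbors among the deaths, and its deaths may have fewer neighbors among the births. The next lemma says that the two effects on $\log Z_S$ cancel.

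\begin{lemma}\label{lem:conserve}
At every level $a\ge1$ we have $[\log Z_S]_a=[\log Z_S]_T+o(h)$, uniformly in $a$.
\end{lemma}

\begin{proof}
Fix $a\le t<T$. For a letter $i$ of time $t$, let $i^+$ be the same letter at time $t+1$. For plain letters,
\begin{equation}\label{eq:shift}
R_{B_{t+1}}-R_{B_t}=\pi_{A_t}(P_{A_t}-P_0),\qquad R_{A_{t+1}}-R_{A_t}=-\pi_{B_t}(P_{B_{t+1}}-P_0).
\end{equation}
In each case the two laws are at total variation distance at most $h/d$. Let $x_i$ be the distance between $P_{i^+}$ and $P_i$. By coupling the incoming messages, $x_i$ is at most $h$ plus the expected sum of $x_{\bar j}$ over the other ports $j$ of the node. For the four port letters this gives
\begin{align*}
x_{B,\mathrm{up}}&\le h+(1-\delta)x_{A,\mathrm{up}},& x_{A,\mathrm{up}}&\le h+x_{B,\mathrm{up}},\\
x_{B,\mathrm{down}}&\le h+(1-\delta)x_{A,\mathrm{down}},& x_{A,\mathrm{down}}&\le h+x_{B,\mathrm{down}}+x_{B,\mathrm{up}}.
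\end{align*}
Hence $x_i=O(\zeta)$ for every letter of time $t$, where $\zeta=h/\delta^2$.

Let $g(P,P')=\iint\log Z\,dP\,dP'$, a symmetric bilinear form. We compare the mean of $\log Z_v$ for a spin of time $t$ and for its shift, changing the incoming laws one at a time. Each change is a signed measure of total mass zero, so only the factor $Z(\eta_e,\eta_{\bar e})$ of $Z_v$ contributes. The changes at one node have total size $O(\zeta)$. By~\eqref{eq:logZ} we may evaluate each of them with the other incoming laws unshifted, at a total cost of $O(\ell\zeta^2)$. So the node terms in~\eqref{eq:bethe} contribute
\begin{equation}\label{eq:nodeterms}
d^2\sum_{i\text{ of time }t}\pi_i\,g(P_i,R_{i^+}-R_i)+O(h\ell\zeta^2)
\end{equation}
to $[\log Z_S]_{t+1}-[\log Z_S]_t$. The edge terms subtract
\[
\frac{d^2}2\sum_{\text{ports }i}\pi_i\bigl(g(P_{i^+},P_{\bar i^+})-g(P_i,P_{\bar i})\bigr)=d^2\sum_{\text{ports }i}\pi_i\,g(P_i,P_{\bar i^+}-P_{\bar i})+O(h\ell\zeta^2),
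\]
where the sums run over time $t$. Since $R_i=P_{\bar i}$ for a port, this cancels the port terms of~\eqref{eq:nodeterms}. By~\eqref{eq:shift}, the plain terms are
\[
d^2\pi_{A_t}\pi_{B_t}\bigl(g(P_{A_t},P_{B_t}-P_{B_{t+1}})+g(P_{A_t},P_0)-g(P_{B_t},P_0)\bigr).
\]
The first value of $g$ is $O(\ell\zeta)$. Under $P_0$ the mean of $\eta(j)$ is at most $\pi_j/\pi_0$. With~\eqref{eq:pointwise} this shows that $\E|Z-1|\le\ell^{O(1)}/d$ in the other two values, and by~\eqref{eq:logZ} they are at most $\ell^{O(1)}/d$ in absolute value. Each step thus changes $[\log Z_S]_t$ by $O(h\ell\zeta^2)$, and $T\ell\zeta^2=O(\Lambda^{11}/\ell)=o(1)$.
\end{proof}

Nothing depends on a cluster of the last time, so it can be erased from the configuration. This bounds $[\log Z_S]_T$ from below. By conservation, it follows that even an observer who knows the past cannot identify the next clusters. This is the step that uses $|I_{T+1}|<\ell+\Lambda+1$.

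\begin{lemma}\label{lem:entropy}
At every level $a\ge1$ we have $[-\log\mathsf P(\sigma_S)]_a\ge\epsilon h/2$.
\end{lemma}

\begin{proof}
For a cluster $S$ of time at least $a$, let $\sigma^0_S$ give its births type $0$ and its deaths type $A_\infty$. This preserves the classes, so $Z_S\ge\mu(\sigma_S^0)\prod\Lk_e(\sigma^0_e)$. Use this at time $T$. The law of the shape of a cluster does not depend on its time, so~\eqref{eq:posterior} and Lemma~\ref{lem:conserve} give
\begin{equation}\label{eq:three}
[-\log\mathsf P(\sigma_S)]_a\ge\Bigl[\log\frac{\mu(\sigma^0_S)}{\mu(\sigma_S)}\Bigr]_a+\Bigl[\sum_{e\in\partial S}\log\Lk_e(\sigma^0_e)\Bigr]_T-\Bigl[\sum_{e\in\partial S}\log\Lk_e(\sigma_e)\Bigr]_a-o(h).
\end{equation}

Consider the first term. A birth with $r$ ports has $\nu$-weight at most $(1+o(1))hd^{-1-r}$. A death with $r$ ports, $k$ of them down, has weight at most $(1+o(1))hd^{-1-r}(1-1/k_0)^{k_0-k}$. The spins that replace them have weights $1-o(1)$ and $(1-o(1))\ell/d$. Each edge of the cluster contributes $\log h-2\ell+o(1)$. Births, deaths and edges of time $a$ have masses $h$, $(1-\delta)h$ and $(2-O(\delta))h$. The terms $r\ell$ cancel exactly against the terms $-2\ell$. Since $k$ has mean $1$ and $\delta\Lambda=o(1)$, the first term is at least
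\begin{equation}\label{eq:prior}
h\bigl(\ell+\Lambda+1-1/k_0-o(1)\bigr).
\end{equation}

For a plain letter $i\ne0$ put $\kappa(i)=d\,\E_Q[\Lk(i)\log\Lk(i)]$. Let $\varphi(x)=(1-x)\log(1-x)+x$, so that $0\le\varphi(x)\le x$ and $\varphi(1)=1$. We have $\E_Q\Lk(i)=1$. By~\eqref{eq:pointwise}, $\Lk\log\Lk-\Lk+1$ differs from $\varphi(x)$, where $x=\eta(F_i)$, by $O(x\ell^2/d+\ell^2/d^2)$. Hence $\kappa(i)=d\,\E_Q\varphi(\eta(F_i))+o(1)$. By the same estimate it does not matter which port letters are counted in $F_i$. Put $\kappa=d\,\E_Q\varphi(\eta(B_{\ge a}))\le|B_{\ge a}|$. As the classes are observed,
\begin{gather*}
\kappa(B_a)=|I_a|+\kappa+o(1),\qquad \kappa(A_\infty)=M_0+|B_{<a}|+\kappa+o(1),\\
\kappa(A_a)\le M_0+|B_{<a}|+o(1).
\end{gather*}
The third bracket in~\eqref{eq:three} equals $h(\kappa(B_a)+(1-\delta)\kappa(A_a)+o(1))$. In the second, the deaths contribute $h((1-\delta)\kappa(A_\infty)+o(1))$, because $R_{A_T}=R_{A_\infty}$. The births contribute $o(h)$, because $\Lk(B_T)\le2$ and $\E_Q|\Lk(0)-1|=O(\ell^2/d^2)$. The difference of the two brackets is therefore at least
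\[
-h\bigl(|I_a|+\delta\kappa+o(1)\bigr)\ge-h\bigl(|I_{T+1}|+o(1)\bigr).
\]
Adding~\eqref{eq:prior} gives $h(\epsilon-1/k_0-o(1))$.
\end{proof}

\paragraph{From uncertain clusters to uncertain nodes}
A cluster can almost be read off from the past and from the set of later births. So Lemma~\ref{lem:entropy} forces many births to be uncertain. For a function $f$ of a message put $\|f\|^2=d\,\E_Qf^2$.

\begin{lemma}\label{lem:overlap}
At level $0$ we have $\|\eta(I_t)\|^2\le M_0$ for $1\le t\le T$.
\end{lemma}

\begin{proof}
Let $q(v)$ be the probability that $v\in I_t$ given the tail $\sigma$-field of the whole tree, and let $\hat I=\{q>1/2\}$. Then
\[
\|\eta(I_t)\|^2\le\av{q^2}=|I_t|-\av{q(1-q)}\le|I_t|-\tfrac12|\hat I\sd I_t|.
\]
It suffices to show that $|\hat I\sd I_t|\ge2\delta h(t-1)$.

Fix $1\le a<t$. The observer at level $a$ knows $\hat I$. Call a free node a \emph{candidate} if it has no neighbor in $B_{<a}$ and at most two in $A_{\ge a}$. Every birth of time $a$ is a candidate, and its neighbors in $A_{\ge a}$ are exactly its neighbors in its cluster. The neighbors of a node of type $0$ lie in $I_a$ independently, each with probability $(|I_a|+o(1))/d$. So the mass of the candidates, and the expected number of candidates adjacent to a death, are $O(d\ell^2e^{-M_0})=O(\ell^{c_0+2})$.

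Put $\beta=\ell^{-c_0-5}$. Starting from a candidate or a node of $A_{\ge a}$, the observer guesses a cluster with that top by moving away from it, as follows. From a candidate, it continues to all further neighbors in $A_{\ge a}$. From a node of $A_{\ge a}$, it continues to each further candidate neighbor independently, with probability $1-\beta$ if that neighbor is in $\hat I$ and with probability $\beta$ otherwise. The rooted subtree determines the spins of a cluster of time $a$. Let $w(S)$ be $\beta$ times the probability of guessing $S$. Since $w$ is known to the observer,
\[
\Bigl[\log\frac{w(S)}{\mathsf P(\sigma_S)}\Bigr]_a\le\Bigl[\frac{w(S)}{\mathsf P(\sigma_S)}\Bigr]_a\le d\,\E\!\!\sum_{S\text{ with top }\circ}\!\!w(S)=O(\beta\ell^{c_0+2})=o(\delta h).
\]
A \emph{mistake} is a pair $(v,u)$, where $v$ is a death of time $a$ and $u$ is a candidate neighbor other than its parent, for which the true cluster requires the choice of probability $\beta$. Each mistake, and each top, adds $\log(1/\beta)=O(\Lambda)$ to $-\log w$. Each other choice adds at most $2\beta$. The tops have mass at most $2\delta h$. If $m_a$ is the mass of the mistakes, Lemma~\ref{lem:entropy} gives
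\begin{equation}\label{eq:mistakes}
\epsilon h/2\le O(\Lambda)(m_a+\delta h).
\end{equation}

Suppose that $(v,u)$ is a mistake with $u\notin\hat I\sd I_t$. The children of $v$ lie in $I_t$, so $u$ must be a free node of $I_t$ that is joined to $v$ by a plain edge. Then $u$ is a birth, and $v$ and the cluster neighbors of $u$ all lie in $A_{\ge a}$. Since $u$ is a candidate, it lacks a port. Such births have mass at most $3\delta h(t-1)$. Moreover, a node $u$ takes part in at most two mistakes over all $a$, since at the first of them it has at most two neighbors in $A_{\ge a}$. Hence $\sum_{a<t}m_a\le2|\hat I\sd I_t|+6\delta h(t-1)$. Summing~\eqref{eq:mistakes} over $a<t$ gives
\[
|\hat I\sd I_t|\ge\bigl(\Omega(\epsilon/\Lambda)-O(\delta)\bigr)h(t-1)\ge2\delta h(t-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
We work at level $0$. Let $\chi_i=\int(dP_i/dP_0)^2\,dP_0-1$, and put $\Gamma(j,j')=\E_Q[\Lk(j)\Lk(j')/\Lk(0)]$. A message is a function of $d-1$ incoming messages. By data processing,
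\begin{equation}\label{eq:chi}
1+\chi_i\le\E\prod_{k=2}^d\Gamma(\sigma_k,\sigma'_k),
\end{equation}
where $\sigma$ and $\sigma'$ are independent samples from $\nu$ conditioned on $\sigma_1=\sigma'_1=i$. Each has at most $k_0+1$ ports. Any $r$ given ports of $\sigma$ among these positions all fall on ports of $\sigma'$ with probability $O(d^{-r})$.

We first prove a crude bound. Let $i\ne0$, and let $j$ be the plain letter of the same type. By~\eqref{eq:pointwise},
\[
\Gamma(j,j)=1+\E_Q\frac{(\Lk(j)-\Lk(0))^2}{\Lk(0)}\le1+\frac{\|\eta(F_j)\|^2+o(1)}d.
\]
Also $\Gamma\le2$ when one of the letters is plain, and $\Gamma=O(d/(\delta h))$ for two ports. So~\eqref{eq:chi} gives $1+\chi_i\le O((\delta h)^{-k_0-1})\exp\|\eta(F_j)\|^2$. By the choice of $c_0$,
\begin{equation}\label{eq:crude}
\|\eta(F_j)\|^2\le M_0+1\quad\Longrightarrow\quad1+\chi_i\le d\ell^{-7}.
\end{equation}
In the other direction, $Q\ge\pi_0P_0$ gives $\|\eta(i)\|^2\le2d\pi_i^2(1+\chi_i)$. Hence any set $F$ of nonzero letters that satisfy the conclusion of~\eqref{eq:crude} has $\|\eta(F)\|=O(\ell^{-5/2})$.

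We verify the hypothesis of~\eqref{eq:crude} for $B_T,B_{T-1},\dots,B_1$ in turn. The set $F_{B_t}$ consists of $I_t$, of $B_{>t}$, and of letters of total probability $O(h/d)$. The last of these add only $O(h)$ to the squared norm. By Lemma~\ref{lem:overlap} and induction,
\[
\|\eta(F_{B_t})\|^2\le\bigl(\sqrt{M_0}+O(\ell^{-5/2})\bigr)^2+O(h)\le M_0+1.
\]
For the types $A_t$ and $A_\infty$ we have $F_j\subset I_1\cup B$, and the same bound applies. Thus $\chi=\max_i\chi_i\le d\ell^{-7}$.

Finally we show that $\chi=0$. We have $R_0\ge P_0/2$ and
\[
R_j-R_0=\sum_i(\psi(j,i)-\psi(0,i))\,\pi_i\,(P_i-P_0).
\]
The absolute values of the coefficients add up to $O(\ell/d)$ for plain $j$, and to at most $2$ for a port. Now $\Gamma(j,j')-1$ is the inner product of $dR_j/dR_0-1$ and $dR_{j'}/dR_0-1$ in $L^2(R_0)$. It is therefore $O(\ell^2\chi/d^2)$ for two plain letters, $O(\ell\chi/d)$ for a plain letter and a port, and $O(\chi)$ for two ports. Since $\ell^2\chi/d=o(1)$, inequality~\eqref{eq:chi} gives $\chi\le O(\ell^2\chi/d)$. So $\chi=0$, all the laws $P_i$ coincide, and $\eta_e=\pi$ almost surely. The field is non-reconstructible.
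\end{proof}

\end{document}
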